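# The exact smoothness of hairs of entire functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Viana proved that the hairs of $\lambda e^z$ are $C^\infty$ and asked whether they are analytic. We show that they are *quasianalytic*, and we find their optimal Denjoy–Carleman class. The same holds for all maps $Pe^Q$ and for exponential parameter rays. As a consequence, the Taylor series of a non-trivial exponential hair at a single point determines $\lambda$. This class is also a general limit on smoothness: an Eremenko–Lyubich function of finite order has at most countably many disjoint smoother arcs in its escaping set. Finally, we answer negatively, for the whole Eremenko–Lyubich class, a question of Cui, Huang and Wang on Cantor bouquets with analytic hairs.

## 1. Introduction

Let $f$ be a transcendental entire function and $I(f)=\{z:f^n(z)\to\infty\}$. The Eremenko–Lyubich class $\mathcal B$ consists of those $f$ whose set of singular values is bounded. An *escaping arc* is a compact arc on which $f^n\to\infty$ uniformly. Every compact subarc of a hair (dynamic ray) that avoids the endpoint is an escaping arc. We write $f_\lambda(z)=\lambda e^z$.

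### Known results

- Hairs were found by Devaney and Krych [DK]. They exist for all $f_\lambda$ [SZ] and for all $f\in\mathcal B$ of finite order [Bar, RRRS].
- Viana [V] proved that exponential hairs are $C^\infty$ and asked whether they are analytic; see [BR, Question 7.19]. Kisaka and Shishikura [KS] extended smoothness to $Pe^Q$, with $P,Q$ polynomials.
- Förster and Schleicher [FS] proved that exponential parameter rays are $C^1$.
- Comdühr [Co] found $f\in\mathcal B$ of finite order with nowhere differentiable hairs.
- Cui, Huang and Wang [CHW] proved that for $0<\lambda<1/e$ the only analytic hairs of $f_\lambda$ are the preimages of the real one. They left the case of $Pe^Q$ open. They also asked whether some entire function has a Cantor bouquet Julia set whose hairs are analytic.

### New results

Define $\Lambda(x)=1$ for $0\le x\le e$, and $\Lambda(e^x)=x\Lambda(x)$ for $x\ge1$. Thus
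$$\Lambda(x)=\log x\cdot\log\log x\cdot\log\log\log x\cdots,$$
where the product runs over all iterated logarithms that exceed $1$. Consider the bounds
$$|\phi^{(k)}|\le M\,k!\,(\eta\Lambda(k))^k\qquad(k\ge0).\tag{1}$$
A smooth function $\phi$ is of *class $\mathcal Q$* if, on each compact interval, (1) holds for some $\eta$ and $M$. It is of *class $\mathcal Q_0$* if, on each compact interval, (1) holds for every $\eta>0$ with some $M=M(\eta)$. An arc is of one of these classes if it locally has a parametrization in that class with non-vanishing derivative.

The class $\mathcal Q$ is quasianalytic: its functions are determined by their Taylor series at one point. It is contained in every Gevrey class of order greater than $1$. The class $\mathcal Q_0$ contains the analytic functions and all of Denjoy's classes, which use a fixed finite number of iterated logarithms.

**Theorem A (exact smoothness).** *Let $f=Pe^Q$ with $P\not\equiv0$ and $\deg Q\ge1$, and let $\gamma$ be an escaping arc of $f$.*

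1. *The arc $\gamma$ is of class $\mathcal Q$ near every interior point that is not a critical point of an iterate of $f$.*
2. *If some subarc of $\gamma$ is of class $\mathcal Q_0$, for instance analytic, then $f^n(\gamma)$ lies in a line through $0$ for all large $n$. For $f=f_\lambda$ with $\lambda\in\mathbb C\setminus\{0\}$, this forces $\lambda>0$ and $f^n(\gamma)\subset\mathbb R$.*
3. *Every parameter ray of the family $f_\lambda$ is of class $\mathcal Q$. Any subarc of class $\mathcal Q_0$ lies in the positive real $\lambda$-axis.*

Call an escaping arc of $f_\lambda$ *non-trivial* if no iterate maps it into $\mathbb R$.

**Theorem B (rigidity).** *Let $\gamma$ be a non-trivial escaping arc of $f_\lambda$, and let $h$ be holomorphic and injective near $\gamma$. If $h(\gamma)$ is an escaping arc of $f_\mu$, then $\mu=\lambda$ and $f_\lambda^m\circ h=f_\lambda^n$ near $\gamma$ for some $m,n$.*

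*Moreover, if $\gamma$ has contact of infinite order with an escaping arc of $f_\mu$ at a point interior to both, then $\mu=\lambda$ and the two arcs coincide near that point.*

**Theorem C (a general limit on smoothness).** *Let $f\in\mathcal B$ have finite order. Every family of pairwise disjoint arcs of class $\mathcal Q_0$ in $I(f)$ is countable. In particular, in any family of disjoint hairs, all but countably many are nowhere analytic.*

A *logarithmic tract* is a component of $\{|f|>r\}$ on which $f$ is a universal covering of $\{|z|>r\}$. Every $f\in\mathcal B$ has one.

**Theorem D (no analytic bouquets).** *Let $f$ be an entire function with a logarithmic tract, of any order of growth. Suppose that every component of the Julia set $J(f)$ is a hair, meaning the image of a proper injective curve $[0,\infty)\to\mathbb C$. Then uncountably many of these hairs have no analytic tail.*

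The hypothesis on $J(f)$ holds for Cantor bouquets. So Theorem D answers Question 1 of [CHW] negatively throughout $\mathcal B$, even if countably many exceptional hairs are allowed. We do not settle that question for functions without a logarithmic tract.

The use of reflection with the two-constants theorem comes from [CHW]; we apply it on shrinking discs. The ordering by speed of escape in §2 follows [Bar, RRRS]. Lemma 7 is a version of an inequality of Bang [Ban]. Transfinite extensions of Denjoy's classes, of which $\mathcal Q$ is the first, occur in Écalle's work on germs at $+\infty$ [Ec].

## 2. Preliminaries

The letters $c,C$ denote positive constants that may change from line to line. We write $u\asymp v$ if $c\le u/v\le C$.

### 2.1 The weight

The function $\Lambda$ is nondecreasing. Induction on its defining relation shows that $\Lambda(x)/x$ is nonincreasing. Put
$$A(x)=\int_1^x\frac{dy}{y\Lambda(y)}.$$
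Then $A(e^x)=A(x)+1$ for $x\ge1$, so $A(\infty)=\infty$. For each fixed $C>0$,
$$A(Cx)-A(x)\to0\quad\text{and}\quad A(x^C)-A(x)\to0\qquad(x\to\infty).\tag{2}$$

The log-convex sequence $m_k=\Lambda(1)\cdots\Lambda(k)$ satisfies $(\Lambda(k)/e)^k\le m_k\le\Lambda(k)^k$. Hence $\mathcal Q$ and $\mathcal Q_0$ are the Roumieu and Beurling classes of the weight $k!\,m_k$. Since $\sum 1/(k\Lambda(k))=\infty$, the Denjoy–Carleman theorem shows that $\mathcal Q$ is quasianalytic.

Both classes are stable under composition and local inversion [RS, Theorems 1 and 2]. So the class of an arc is conformally invariant, and an arc of either class is locally the graph of a function of that class.

### 2.2 Logarithmic coordinates

We recall the construction of [EL]. Let $f\in\mathcal B$. After a linear conjugacy, $f(0)$ and all singular values lie in a small disc about $0$. Let $F(z)=\log f(e^z)$ be a holomorphic branch on $\{|f(e^z)|>1\}$. Each component $T$ of this set is called a *tract*. It is disjoint from its translates by non-zero multiples of $2\pi i$, and $F$ maps it conformally onto the right half-plane $\mathbb H$.

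By Koebe's theorem, the inverse $G_T:\mathbb H\to T$ satisfies $|G_T'(w)|\le4\pi/\operatorname{Re}w$. Let $z,w\in T$, with $u=\operatorname{Re}F(z)\le v=\operatorname{Re}F(w)$ and $D=|F(z)-F(w)|$. Then
$$\frac{|z-w|}{4\pi}\le\min\Big\{\frac Du,\ \ \log\frac vu+\frac Dv,\ \ 2\log\Big(1+\frac Du\Big)+1\Big\}.\tag{3}$$
The three bounds come from integrating $|G_T'|$ along three paths from $F(z)$ to $F(w)$. The first is the segment. The second goes horizontally and then vertically. The third goes right by $D$, across, and back.

Fix $R\ge100$. Let $J_R$ be the set of $z$ such that $z_n=F^n(z)$ is defined and $\operatorname{Re}z_n\ge R$ for all $n\ge0$. A connected subset of $J_R$ has an *address* $(T_n)$, with $z_n\in T_n$ for all its points. By induction, the inverse branch $\Phi_n=G_{T_0}\circ\dots\circ G_{T_{n-1}}$ satisfies, for $n\ge1$,
$$\Phi_n\text{ is univalent on }D(z_n,\tfrac12\operatorname{Re}z_n),\quad\text{and}\quad|\Phi_n'|\le\prod_{j=1}^n\frac{8\pi}{\operatorname{Re}z_j}\ \text{ there.}\tag{4}$$

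For the rest of this section $f$ has finite order. Its tracts then have bounded slope [RRRS, §5]. So there are $\rho,C_0\ge1$ such that
$$\log\operatorname{Re}F(z)\le\rho\operatorname{Re}z,\qquad|z-w|\le C_0\max(\operatorname{Re}z,\operatorname{Re}w)\tag{5}$$
whenever $z,w$ lie in the same tract and have real parts at least $R$. Put $C_1=3C_0$.

**Lemma 1.** *There is $K>1$ with the following property. Let $z,w\in J_R$ lie in the same tract, with $|z_1-w_1|\le C_1\max(\operatorname{Re}z_1,\operatorname{Re}w_1)$ and $\operatorname{Re}w>K\operatorname{Re}z$. Then*
$$\operatorname{Re}w_1\ge e^{\operatorname{Re}w/20}\operatorname{Re}z_1>K\operatorname{Re}z_1.$$

*Proof.* If $K$ is large, (3) gives
$$|\log(\operatorname{Re}w_1/\operatorname{Re}z_1)|\ge|z-w|/4\pi-C_1\ge\operatorname{Re}w/20.$$
If the logarithm were negative, then $\rho\operatorname{Re}z\ge\log\operatorname{Re}z_1\ge\operatorname{Re}w/20$. This is false for $K>20\rho$. ∎

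**Lemma 2.** *Let $\gamma:[0,1]\to J_R$ be an arc and $x_n=\operatorname{Re}F^n\circ\gamma$. After reversing $\gamma$ if necessary, the following holds for all $0<t<t'\le1$. The numbers $X_n=\max_{[0,t]}x_n$ and $Y_n=\min_{[t',1]}x_n$ tend to $\infty$, and*
$$\liminf\,(A(Y_n)-A(X_n))>0,\qquad\log X_n=o(\log Y_n).$$

*Proof.* For distinct $z,w\in\gamma$, the first bound in (3) gives $|z_n-w_n|\to\infty$. The second bound and (5) then give $|\log(\operatorname{Re}w_n/\operatorname{Re}z_n)|\to\infty$.

Write $z\prec w$ if $\operatorname{Re}w_n>K\operatorname{Re}z_n$ for some $n$. By Lemma 1 this inequality persists, so exactly one of $z\prec w$ and $w\prec z$ holds. Both conditions are open, and the set of parameter pairs $u<u'$ is connected. We may therefore assume that $\gamma(u)\prec\gamma(u')$ whenever $u<u'$.

By compactness and Lemma 1, $Y_{n+1}\ge e^{Y_n/20}X_{n+1}$ for large $n$. Hence $Y_n\to\infty$ and $Y_n/X_n\to\infty$. The same argument for the pair $t/2<t$ gives $X_n\to\infty$.

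Put $y_n=Y_n/40$ and $\xi_n=2\rho X_n$. For large $n$ we have $y_{n+1}\ge e^{y_n}$ and, by (5), $\xi_{n+1}\le e^{\xi_n}$. So $A(y_n)-A(\xi_n)$ is eventually positive and nondecreasing. This proves the first displayed assertion. The second follows from it and (2). ∎

## 3. Quasianalyticity

### 3.1 Towers

We treat hairs and parameter rays together. Let $\gamma$ be a compact arc in a disc $U$. A *tower* over $\gamma$ is a sequence
$$W_{n+1}(\zeta)=F_n(\zeta,W_n(\zeta))-2\pi is_{n+1},\qquad s_{n+1}\in\mathbb Z,\tag{6}$$
with $W_0$ holomorphic on $U$, that has the following two properties.

- **(T1)** The $F_n$ come from a finite set of holomorphic functions on $U\times\{\operatorname{Re}W>R_0\}$. For some $\delta_0>0$, they satisfy $F_n=e^W(1+O(e^{-\delta_0\operatorname{Re}W}))$ uniformly for $|\operatorname{Im}W|\le\operatorname{Re}W$.
- **(T2)** Uniformly on $\gamma$, we have $x_n:=\operatorname{Re}W_n\to\infty$ and $\log(1+|s_{n+1}|)=o(x_n)$. Also $|\operatorname{Im}W_n|\le\pi$ and $|W_n'|\ge1$ on $\gamma$.

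We freely discard initial terms and shrink $\gamma$ and $U$ about a given interior point.

**Hairs.** Let $f=Pe^Q$ and let $\gamma$ be an escaping arc. After a linear conjugacy, $Q(z)=z^d/d+\cdots$. If $z^d$ is a large negative number, then $|f(z)|<1$. So for large $n$ we can write, on all of $\gamma$,
$$f^n=\omega_ne^{W_n/d},\qquad|\operatorname{Im}W_n|<\pi,$$
where $\omega_n$ is a constant $d$-th root of unity. Then (6) holds on $\gamma$, with $s_{n+1}$ constant and
$$F_n(W)=d\,Q(\omega_ne^{W/d})+d\log P(\omega_ne^{W/d})=e^W+(\deg P)W+\sum_{j=-\infty}^{d-1}c_je^{jW/d}.\tag{7}$$
We fix one branch of the logarithm for each root of unity, so (T1) holds.

Let $a$ be an interior point of $\gamma$ that is not critical for any iterate. Since $|F_n'(W_n)|\ge2$ for large $n$, we have $|W_n'|\to\infty$ uniformly near $a$ on $\gamma$. The map $f$ belongs to $\mathcal B$ and has finite order. For large $m$, a branch of $\log f^m$, in the normalization of §2.2, maps a subarc about $a$ injectively into $J_R$. Lemma 2 gives $b\in\gamma$ with $x_n(b)=o(x_n)$ uniformly near $a$. Evaluating (6) at $b$ gives $|s_{n+1}|\le e^{x_n(b)}$. So (T2) holds near $a$.

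**Parameter rays.** For $\lambda=e^\kappa$, the map $f_\lambda$ is conjugate to $e^z+\kappa$. Its singular orbit is $u_0=\kappa$, $u_{n+1}=e^{u_n}+\kappa$. Put $E(t)=e^t-1$. Along a parameter ray $\kappa(t)$ there are integers $s_n$ with
$$u_n=E^n(t)+2\pi is_n+o(1)$$
locally uniformly in $t$; see [FS, Theorem 3.7] and [SZ, Proposition 3.4]. Also $du_n/d\kappa\to\infty$ at every point of the ray [BBS, Lemma 6].

Take $\zeta=\kappa$, $W_n=u_n-2\pi is_n$ and $F_n=e^W+\kappa$. The bound on $s_{n+1}$ follows as above, using a point $b$ with smaller $t$. The inequality $|W_n'|>1$ is an open condition, and for large $n$ it persists because $W_{n+1}'=e^{W_n}W_n'+1$. So we have a tower near every point of the ray.

### 3.2 Estimates for a tower

Let $\operatorname{Log}$ be the principal branch. Put
$$\psi_n(\zeta,W)=\operatorname{Log}\big(e^{-W}(F_n(\zeta,W)-2\pi is_{n+1})\big),$$
so that $W_{n+1}=\exp(W_n+\psi_n(\cdot,W_n))$. By (T1), (T2) and Cauchy's estimates, we may assume the following for some $\delta\in(0,1)$. For each $a\in\gamma$, the function $\psi_n$ and its first partial derivatives are bounded by $e^{-\delta x_n(a)}$ on $U\times D(x_n(a),x_n(a)/3)$.

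Comparing imaginary parts gives $\operatorname{Log}W_{n+1}=W_n+\psi_n$ on $\gamma$. Hence, on $\gamma$,
$$\operatorname{Im}W_n=O(e^{-\delta x_n}),\qquad x_{n+1}=e^{x_n}(1+O(e^{-\delta x_n})).\tag{8}$$
Up to factors $1+O(e^{-\delta x_n})$, we also have $W_{n+1}'=x_{n+1}W_n'$ and $\Lambda(x_{n+1})=x_n\Lambda(x_n)$. Define $r_n=1/\Lambda(x_n)$, so that $r_n\ge1/x_n$. Then, uniformly on $\gamma$,
$$|W_n'|\asymp x_1\cdots x_n\asymp x_n/r_n\asymp1/r_{n+1}.\tag{9}$$
In particular $|W_n'|\to\infty$, so conformal changes of $\zeta$ locally take towers to towers.

**Lemma 3.** *There is $c>0$ such that, for all $a\in\gamma$ and all $n$, the function $W_n$ is holomorphic on $D_n(a)=D(a,cr_n(a))$ and maps this disc into $D(x_n(a),x_n(a)/4)$.*

*For each fixed $B$ and large $n$, the function $W_n$ is holomorphic on $D(a,Br_n(a))$. Uniformly on that disc,*
$$W_{n-1}(\zeta)=W_{n-1}(a)+W_{n-1}'(a)(\zeta-a)+o(1),\qquad W_n=e^{W_{n-1}+o(1)}.\tag{10}$$
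*Consequently $|W_n|\le C_Bx_n(a)$ and $|W_n'|\le C_Bx_n(a)^2$ there.*

*Proof.* Write $x_n=x_n(a)$ and $\rho_n=\beta x_n/|W_n'(a)|$, where $0<\beta\le1/10$. We show by induction that $|W_n-W_n(a)|\le2\beta x_n$ on $D(a,\rho_n)$.

If this holds for $n$, then for $|\zeta-a|\le\rho_n/2$ Cauchy's estimates give
$$|W_n(\zeta)-W_n(a)-W_n'(a)(\zeta-a)|\le4\beta x_n|\zeta-a|^2/\rho_n^2.\tag{11}$$
We have $\rho_{n+1}=(1+o(1))\rho_n/x_n$. So on $D(a,\rho_{n+1})$, the function $W_n+\psi_n$ differs from its value at $a$ by at most $1.3\beta$. Exponentiating proves the claim for $n+1$.

This step is valid beyond an index that does not depend on $\beta$. We discard the earlier terms, and then choose $\beta$ so small that the claim holds for $n=0$ and all $a\in\gamma$. The lemma follows from (9) and (11). ∎

**Proposition 4.** *Near each interior point, $\gamma$ has a parametrization $g$ of class $\mathcal Q$ with $g'\ne0$. Its inverse $\theta$ satisfies*
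$$W_n=\exp^{\circ n}(\theta)+O(e^{-\delta x_n})\quad\text{on }\gamma.\tag{12}$$
*There are also real-analytic curves $g_n\to g$ in $C^1$ with the following property. If $t=\theta(a)$, then $|g(t)-g_n(t)|\le Ce^{-\delta x_{n+1}(a)}$, and $g_n$ extends holomorphically to $D(t,c'r_n(a))$ with $|g_n'|\le C$.*

*Proof.* **Step 1: construction of $\theta$.** By (8), we may assume that $\operatorname{Log}$ maps $D(x_{j+1},x_{j+1}/3)$ into $D(x_j,1)$ for all $j$. So
$$\theta_n=\operatorname{Log}^{\circ n}(W_n+\psi_n)$$
is holomorphic on each $D_n(a)$. On that disc $\theta_{n-1}=\operatorname{Log}^{\circ n}W_n$, and therefore
$$|\theta_n-\theta_{n-1}|\le e^{-\delta x_n(a)}\quad\text{on }D_n(a).\tag{13}$$
Thus $\theta_n$ converges uniformly on $\gamma$ to a function $\theta$, which is real by (8). The same argument, started at index $n$, gives (12).

**Step 2: $\theta$ is bi-Lipschitz.** The chain rule and (9) give $|\theta_n'|\asymp1$ on $\gamma$. Let $D_n'(a)$ be the disc about $a$ with half the radius of $D_n(a)$. By (13),
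$$|\theta_n'-\theta_{n-1}'|\le Cx_n(a)e^{-\delta x_n(a)}\quad\text{on }D_n'(a).$$
These bounds are summable, uniformly in $a$. Let $v$ be the derivative, at the given interior point, of some $\theta_j$ with $j$ large. After shrinking $\gamma$, there is a large $m$ such that
$$|\theta_n'-v|\le|v|/2\quad\text{on }D_n'(a)\qquad(n\ge m,\ a\in\gamma).$$
So the $\theta_n$ are uniformly bi-Lipschitz on these discs. Shrink $\gamma$ again so that $\gamma\subset D_m'(a)$ for all $a\in\gamma$.

Given $a\ne b$ in $\gamma$, let $n$ be maximal with $b\in D_n'(a)$. Then $|a-b|\ge c/x_{n+1}(a)$. Lemma 3 and (8) give $x_{n+1}(b)\ge x_{n+1}(a)^{1/2}$. Hence
$$|\theta-\theta_n|\le2\exp(-\delta x_{n+1}(a)^{1/2})$$
at both $a$ and $b$. Since $m$ is large, this is a small fraction of $|a-b|$. So $\theta$ maps $\gamma$ onto an interval and is bi-Lipschitz. Let $g=\theta^{-1}$.

**Step 3: derivative bounds.** Let $t=\theta(a)$. For large $n$, the image $\theta_n(D_n'(a))$ contains a disc $D(t,c'r_n(a))$. Let $g_n$ be the inverse of $\theta_n$ on that disc. Then $|g_n'|\le C$ and $|g_n(t)-a|\le Ce^{-\delta x_{n+1}(a)}$. This estimate and the injectivity of $\theta_n$ on $D_n'(a)$ show that the inverses for nearby $t$ agree. So they define one real-analytic curve $g_n$.

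By (13), $|g_n-g_{n-1}|\le Ce^{-\delta x_n}$ on $D(t,c'r_n)$, where $x_n=x_n(a)$. For $k\ge1$ we have $\Lambda(x)\le\Lambda(k)\max(1,x/k)$ and $(x/k)^ke^{-\delta x/2}\le(2/\delta)^k$. Cauchy's estimate now gives
$$|(g_n-g_{n-1})^{(k)}(t)|\le Ck!\Big(\frac{\Lambda(x_n)}{c'}\Big)^ke^{-\delta x_n}\le Ck!\Big(\frac{2\Lambda(k)}{c'\delta}\Big)^ke^{-\delta x_n/2}.$$
Summing over $n$ shows that $g_n\to g$ with all derivatives and that $g\in\mathcal Q$. Finally, $g'\ne0$ because $g$ is bi-Lipschitz. ∎

This proves Theorem A(1) and the first assertion of A(3).

## 4. Optimality and rigidity

Consider a tower over $\gamma$, which is now known to be smooth. Fix an interior point $a$ and write $x_n=x_n(a)$, $r_n=r_n(a)$. Call a sequence *negligible* (at $a$) if it is $O(e^{-Nx_n})$ for every $N$. In the next lemma, the hypotheses are required for each fixed $B\ge1$ and all sufficiently large $n$.

**Lemma 5.**

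1. *Let $u_n$ be holomorphic on $D(a,Br_n)$ with $|u_n|\le C_Bx_n$. Suppose that $|u_n(b)|\le Ce^{-\delta x_n(b)}$ for $b\in\gamma\cap D(a,Br_n)$, up to a uniformly negligible error. Then $u_n(a)$ is negligible.*
2. *Let $\phi$ be a $C^1$ parametrization of $\gamma$ near $a$, with $\phi(0)=a$ and $\phi'(0)\ne0$. Let $p_n$ be holomorphic on $D(0,Br_n)$, with $p_n'\to\phi'(0)$ uniformly there. Suppose that $p_n-\phi$ is uniformly negligible on $(-Br_n,Br_n)$. Then $\operatorname{Im}W_n(a)$ is negligible.*

*Proof.* (1) By (9), $|W_{n-1}'(a)|r_n\ge c_0>0$. On $\gamma$, the function $W_{n-1}$ is real up to $o(1)$. The two branches of $\gamma$ at $a$ leave in opposite directions. So (10) shows that on one of them
$$x_n(b)\ge e^{c_0B/3}x_n\qquad\text{for }Br_n/2\le|b-a|\le Br_n.$$
This part of $\gamma$ crosses the annulus. By Beurling's projection theorem, its harmonic measure in $D(a,Br_n)$, seen from $a$, is at least an absolute constant $\tau>0$. The two-constants theorem gives
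$$\limsup_{n\to\infty}\frac{\log|u_n(a)|}{x_n}\le-\tau\delta e^{c_0B/3}.$$
Now let $B\to\infty$.

(2) The reflection $S_n(\zeta)=p_n\big(\overline{p_n^{-1}(\zeta)}\big)$ maps $D(a,Br_n)$ into $D(a,2Br_n)$ for large $n$. It moves the points of $\gamma\cap D(a,Br_n)$ by a negligible amount. By Lemma 3, the holomorphic function $u_n=W_n-\overline{W_n\circ S_n}$ is $O(x_n)$ on the disc, and it equals $2i\operatorname{Im}W_n$ at those points up to a negligible error. Apply (8) and part (1). ∎

**Lemma 6.** *Consider one of the towers of §3.1, over a subarc $\gamma'$ of $\gamma$. Suppose that $\operatorname{Im}W_n(a)$ is negligible at every interior point $a$ of $\gamma'$. For a hair, the conclusions of Theorem A(2) then hold. For a parameter ray, $\lambda>0$ on $\gamma'$.*

*Proof.* By (8), $\operatorname{Im}W_{n+1}(a)$ is negligible. Also
$$|F_n(a,W_n(a))-F_n(a,x_n(a))|\le Ce^{x_n(a)}|\operatorname{Im}W_n(a)|.$$
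Hence
$$\operatorname{Im}F_n(a,x_n(a))-2\pi s_{n+1}\ \text{ is negligible at }a.\tag{14}$$
If $F_n=e^W+\kappa$, this gives $\operatorname{Im}\kappa\in2\pi\mathbb Z$, that is, $\lambda>0$. This covers parameter rays, and it gives $\lambda>0$ for hairs of $f_\lambda$.

For $Pe^Q$, put $h_n(x)=\operatorname{Im}F_n(x)$ for real $x$. By (7), $h_n$ is one of finitely many convergent series $\sum_{j<d}b_je^{jx/d}$. By (12), there are interior points $a,b$ with $x_n(b)-x_n(a)\to\infty$.

Suppose a non-constant series $h$ occurs infinitely often. Its leading non-constant term gives
$$|h(x_n(b))-h(x_n(a))|\ge ce^{-Nx_n(a)}$$
for some $N$ and all large $n$. This contradicts (14) at $a$ and $b$. So $h_n$ is constant for large $n$. Only finitely many constants occur, so (14) gives $h_n\equiv2\pi s_{n+1}$ for large $n$.

Thus $(s_n)$ is bounded, and $F_n-2\pi is_{n+1}$ is real on the real axis. Recall that (6) holds on the whole arc $\gamma$. It gives $W_{n+1}=e^{W_n}(1+o(1))$, so $\operatorname{Im}W_n\to0$ uniformly on $\gamma$. Since $F_n'=e^W(1+o(1))$, integration from $x_n$ to $W_n$ gives $|\operatorname{Im}W_{n+1}|\ge2|\operatorname{Im}W_n|$. Therefore $\operatorname{Im}W_n\equiv0$ on $\gamma$ for large $n$, which means $f^n(\gamma)\subset\omega_n\mathbb R$. For $f_\lambda$ we have $\omega_n=1$. ∎

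**Proof of Theorem A(2) and (3).** Shrink the given subarc of class $\mathcal Q_0$ so that it carries a tower. Let $a$ be an interior point. Let $\phi$ be a parametrization of class $\mathcal Q_0$ with $\phi(0)=a$ and $\phi'(0)\ne0$. Near $0$ we have
$$|\phi^{(j)}|\le j!(\varepsilon_j\Lambda(j))^j\quad(j\ge1),\qquad\varepsilon_j\to0.$$
Put $k=\lfloor x_n\rfloor$, and let $p_n$ be the Taylor polynomial of $\phi$ at $0$ of degree $k-1$. We have $\Lambda(j)r_n\le1$ for $j\le k$. So $|p_n-\phi|\le(B\varepsilon_k)^k$ on $(-Br_n,Br_n)$, which is negligible. On $D(0,Br_n)$,
$$|p_n'-\phi'(0)|\le r_n\sum_{j\ge2}j^3(B\varepsilon_j)^j\to0.$$
Lemmas 5(2) and 6 complete the proof. ∎

**Proof of Theorem B.** A subarc of $\gamma$ carries two towers: the tower $W_n$ of $f_\lambda$, and the tower $\widetilde W_n$ of $f_\mu$ pulled back by $h$. We use the same $\delta$ for both. Let $\theta,\tilde\theta$ be given by Proposition 4.

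Discarding the first term of a tower replaces $\theta$ by $e^\theta$. So we can arrange that $\theta\le\tilde\theta<e^\theta$ at one interior point. If $\tilde\theta<\theta$ at points arbitrarily close to it, we move to such a point and discard one more term of $\widetilde W$. After shrinking the subarc, one of the following two cases holds.

*Case 1: $\max\theta<\min\tilde\theta$ and $\max\tilde\theta<e^{\min\theta}$.* Fix an interior point $a$. By (12) and (9),
$$\min\tilde x_n/x_n(a)\to\infty,\qquad\tilde r_{n-1}(a)/r_n(a)\to\infty.$$
Put $\phi(t)=\tilde g(\tilde\theta(a)+t)$ and $p_n(t)=\tilde g_{n-1}(\tilde\theta(a)+t)$. By Proposition 4 and the first limit, $p_n-\phi$ is negligible. The function $p_n'$ is bounded on a disc of radius $c'\tilde r_{n-1}$. So the second limit gives $p_n'\to\phi'(0)$ uniformly on $D(0,Br_n)$. Lemmas 5(2) and 6 now show that $\gamma$ is trivial, a contradiction.

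*Case 2: $\theta\equiv\tilde\theta$.* Put $u_n=W_n-\widetilde W_n$. By (12), $u_n=O(e^{-\delta x_n})$ on the subarc. By Lemmas 3 and 5(1), $u_n(a)$ is negligible. We have
$$u_{n+1}=e^{W_n}-e^{\widetilde W_n}+b_n,\qquad b_n\in\log\lambda-\log\mu+2\pi i\mathbb Z.$$
So $b_n\to0$. Hence $\lambda=\mu$, and $b_n=0$ for large $n$. Then $|u_{n+1}|\ge2|u_n|$ on the subarc, which forces $u_n\equiv0$ for large $n$. The identity theorem gives $f_\lambda^m\circ h=f_\lambda^n$ near $\gamma$ for suitable $m,n$.

For the last assertion, write both arcs as graphs over their common tangent. The two functions are of class $\mathcal Q$ and have the same Taylor series, so they agree. The common subarc is non-trivial by Theorem A(2). Apply the first part with $h=\mathrm{id}$. ∎

## 5. Proof of Theorem C

We compare two estimates. Lemma 7 limits how quickly two arcs satisfying (1) can approach each other. Proposition 8 shows that nearby arcs in $J_R$ must approach each other at a definite rate. Write $\|\cdot\|_I$ for the supremum norm on $I$.

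**Lemma 7.** *Let $I'\subset I$ be non-degenerate compact intervals with $|I|\le1$. Let $v_j$ be real functions satisfying (1) on $I$, with fixed $M$ and $\eta$. If $0<\|v_j\|_I\to0$, then*
$$\limsup_j\big[A(1/\|v_j\|_{I'})-A(1/\|v_j\|_I)\big]\le2e^8\eta.$$

*Proof.* By (2) we may take $M=1$. Let $v=v_j$, and put $\ell(k)=e^{-8}/(\eta\Lambda(k))$.

We claim that if $k$ is a large real number and $|v|\le e^{-k}$ on an interval $J$ with $I'\subset J\subset I$, then $|v|\le e^{-k/2}$ at all points of $I$ within $\ell(k)$ of $J$. To see this, let $q=\lceil k/8\rceil$. Let $p$ be the Taylor polynomial of $v$ of degree $q-1$ at an endpoint of $J$. Within $\ell(k)$ of that endpoint, $|v-p|\le e^{-8q}\le e^{-k}$. So $|p|\le2e^{-k}$ on the side inside $J$. Chebyshev's inequality gives $|p|\le2\cdot6^qe^{-k}$ on the other side, and the claim follows.

Write $\|v\|_I=e^{-L}$ and $\|v\|_{I'}=e^{-L'}$. Here $L'<\infty$ by quasianalyticity, and we may assume $L'>L$. Put $k_i=2^{-i}L'$, and let $m$ be maximal with $k_m>L$.

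Applying the claim $m$ times gives $|v|\le e^{-k_m}<\|v\|_I$ within distance $\sum_{i<m}\ell(k_i)$ of $I'$. So this sum is at most $1$. Since $k_m\le2L$,
$$A(L')-A(2L)\le\sum_{i<m}\big(A(k_i)-A(k_{i+1})\big)\le\sum_{i<m}\frac2{\Lambda(k_i)}\le2e^8\eta.$$
Now use (2) and $A(e^x)=A(x)+1$. ∎

**Proposition 8.** *Let $f\in\mathcal B$ have finite order, and let $\gamma:[0,1]\to J_R$ be an arc oriented as in Lemma 2. There is $\sigma>0$ with the following property. Let $\tilde\gamma:[0,1]\to J_R$ be an arc for which $\varepsilon=\|\gamma-\tilde\gamma\|_{[0,1]}$ is positive and sufficiently small. Put*
$$\varepsilon'=\max_{1/2\le t\le3/4}\operatorname{dist}(\gamma(t),\tilde\gamma).$$
*Then $A(1/\varepsilon')\ge A(1/\varepsilon)+\sigma$.*

*Proof.* Let $(T_n)$ be the address of $\gamma$, let $x_n=\operatorname{Re}F^n\circ\gamma$, and put
$$X_n=\max_{[0,1/4]}x_n,\qquad Y_n=\min_{[1/2,1]}x_n,\qquad Z_n=\max_{[0,3/4]}x_n.$$

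**Step 1: choice of $n$.** By (5), the part of $F^n(\gamma([0,1/4]))$ with real part in $[2^j,2^{j+1}]$ has diameter $O(2^j)$. So this curve is covered by $O(\log X_n)=O(X_{n-1})$ discs $D(z_n,\frac14\operatorname{Re}z_n)$ with $z\in\gamma([0,1/4])$.

Their images under $\Phi_n$ cover the connected set $\gamma([0,1/4])$. Hence one image has diameter at least $c/X_{n-1}$. By Koebe's theorems, the corresponding point $z$ satisfies
$$\Phi_n\big(D(z_n,\tfrac12\operatorname{Re}z_n)\big)\supset\overline D(z,c_1/X_{n-1}),$$
where $c_1>0$ does not depend on $n$.

Choose $n$ with $c_1/X_n<\varepsilon\le c_1/X_{n-1}$. Then $n\to\infty$ as $\varepsilon\to0$. The disc above contains a point $\tilde z\in\tilde\gamma$. So the address of $\tilde\gamma$ begins with $T_0,\dots,T_{n-1}$, and $|\tilde z_n-z_n|\le X_n/2$. Applying (5) to each of the two image arcs gives
$$|\zeta_n-w_n|\le C_1\max(\operatorname{Re}\zeta_n,\operatorname{Re}w_n,X_n)\qquad(\zeta\in\gamma,\ w\in\tilde\gamma).\tag{15}$$

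**Step 2: $F^n(\tilde\gamma)$ reaches real part $Z_n$.** By Lemma 2, there is $m$ with $x_m(1)>2KZ_m$. For small $\varepsilon$ we have $n>m$, and $w=\tilde\gamma(1)$ satisfies $\operatorname{Re}w_m>KZ_m$. Choose $\zeta\in\gamma([0,3/4])$ with $\operatorname{Re}\zeta_n=Z_n$. Apply Lemma 1 to $\zeta_j,w_j$ for $j=m,\dots,n-1$. Its distance hypothesis follows from (5) for $j<n-1$, and from (15) for $j=n-1$. We obtain $\operatorname{Re}w_n>Z_n$.

**Step 3: the image arcs stay close.** For large $n$ we have $Z_n\ge Y_n>2X_n$. Let $S=\{2X_n\le\operatorname{Re}w\le Z_n\}$. By Steps 1 and 2, $F^n(\tilde\gamma)$ contains a crosscut $\beta$ of $S$ that joins its two sides. Let $t_*<1/2$ be the last parameter with $x_n(t_*)=2X_n$, and put $\alpha=F^n(\gamma([t_*,3/4]))\subset S$.

The translates $\beta+2\pi ik$ lie in different tracts, so $\alpha$ meets at most one of them. Thus, for all $k$ of one parity, $\alpha$ lies entirely above or entirely below $\beta+2\pi ik$ in $S$. Choose $k$ such that $\alpha$ lies above $\beta+2\pi ik$ and below $\beta+2\pi i(k+2)$. Then for every $p\in\alpha$, the segment $[p-4\pi i,p]$ meets $\beta+2\pi ik$.

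Taking $p=F^n(\gamma(t_*))$ and using (15) gives $2\pi|k|\le2C_1X_n+4\pi$. So every point of $\alpha$ lies within $3C_1X_n$ of $\beta$.

**Step 4: pulling back.** By (4) and Lemma 2, $\varepsilon'\le CX_n/Y_n\le Y_n^{-1/2}$ for large $n$. Also $1/\varepsilon<X_n/c_1$. The proposition follows from (2) and Lemma 2. ∎

**Proof of Theorem C.** Suppose there is an uncountable family of disjoint arcs of class $\mathcal Q_0$ in $I(f)$. By Baire's theorem, each has a subarc on which $|f^n|\ge e^R$ for all $n\ge m$, for some $m$. Shrink this subarc into a rational disc $V$ on which a branch $\chi$ of $\log f^m$ is univalent. Its image under $\chi$ lies in $J_R$.

After shrinking again, this image is a graph $\{e^{i\vartheta}(t+ih(t)):t\in I\}$. Here $\vartheta\in\{0,\pi/2\}$, $h\in\mathcal Q_0$, and $I$ is a rational interval of length at most $1$. Identify $I$ affinely with $[0,1]$, in the orientation given by Lemma 2. Let $I'$ correspond to $[1/2,3/4]$.

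Choose a rational $\sigma$ as in Proposition 8, and a rational $\eta>0$ with $2e^8\eta<\sigma$. Then choose an integer $M$ such that $h$ satisfies (1).

There are only countably many choices of $(m,V,\chi,\vartheta,I,I',\sigma,\eta,M)$, so uncountably many arcs share the same data. Their functions $h$ are distinct. Since $C(I)$ is separable, there are $h_j\ne h$ among them with $h_j\to h$ uniformly. Put $v_j=h_j-h$.

The $h_j$ are uniformly Lipschitz. So, in the notation of Proposition 8, $\|v_j\|_I=\varepsilon$ and $\|v_j\|_{I'}\le C\varepsilon'$. That proposition and (2) give
$$\liminf_j\big[A(1/\|v_j\|_{I'})-A(1/\|v_j\|_I)\big]\ge\sigma.$$
This contradicts Lemma 7. ∎

## 6. Proof of Theorem D

After shrinking the tract and rescaling, we may assume that it omits $0$ and that $r=1$. We obtain a conformal map $G:\mathbb H\to T$ with $f(e^{G(w)})=e^w$, where $T$ is disjoint from its translates by non-zero multiples of $2\pi i$. The estimates (3) and (4) hold as before.

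**Step 1: a Cantor set of hairs.** As $w\to\infty$ in $\{\operatorname{Re}w\ge R\}$, we have $\operatorname{Re}G(w)\to\infty$. Otherwise $e^{G(w)}$ would accumulate at a point of the tract, where $\log f$ is continuous. So $\operatorname{Re}G>R$ on
$$\Omega=\{\operatorname{Re}w\ge R\}\setminus D(R,R')$$
if $R'$ is large. For a large integer $k$, the maps $G_0=G+2\pi ik$ and $G_1=G_0+2\pi i$ send $\Omega$ into itself. They are $\frac12$-Lipschitz on $\Omega$. Let $F=G_j^{-1}$ on $G_j(\mathbb H)$.

If the $F$-orbit of $z$ stays in $\Omega$, then $e^z\in J(f)$. Indeed, $z_n$ lies within $\pi$ of the boundary of its tract. By (4), there are points $\zeta^{(n)}\to e^z$ with $|f^{n+1}(\zeta^{(n)})|=1$. But $|f^{n+1}(e^z)|\ge e^R$, so the iterates are not equicontinuous at $e^z$.

Let $p$ be the fixed point of $G_0$, and let $\Gamma$ be the component of $\bigcap_nG_0^n(\Omega)$ containing $p$. This intersection, together with $\infty$, is a nested intersection of continua. So $\Gamma$ is unbounded, by the boundary bumping theorem. Also $G_0(\Gamma)=\Gamma$.

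The exponential is proper and injective on $G_0(\Omega)$. So $\exp\Gamma$ is a tail of a hair, and $\Gamma$ is homeomorphic to $[0,\infty)$. Its endpoint is fixed by $G_0$, and hence equals $p$. We can therefore parametrize $\Gamma\setminus\{p\}$ by $\gamma:\mathbb R\to\Omega$ with $F(\gamma(t))=\gamma(t+1)$.

For $s\in\{0,1\}^{\mathbb N_0}$ define
$$\gamma_s(t)=\lim_{n\to\infty}G_{s_0}\circ\dots\circ G_{s_{n-1}}(\gamma(t+n)).$$
Consecutive terms differ by at most $2\pi2^{-n}$. So $\gamma_s(t)$ is continuous in $(s,t)$, has itinerary $s$, and satisfies $|F^n(\gamma_s(t))-\gamma(t+n)|\le4\pi$. Since $F$ is expanding, $\gamma_s$ is injective. For $s_0=0$, the curves $\exp\gamma_s([0,\infty))$ are disjoint tails of hairs, so they belong to different hairs.

**Step 2: uniform analyticity.** Suppose that only countably many hairs have no analytic tail. For positive integers $m,M$, let $\Sigma_{m,M}$ be the set of $s$ such that $\gamma_s([m,m+3])=\phi([0,1])$, for some $\phi$ that is univalent and bounded by $M$ on the complex $1/M$-neighbourhood of $[0,1]$.

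These sets are closed, by the theorems of Montel and Hurwitz. They cover all but countably many $s$ with $s_0=0$. By Baire's theorem, one of them contains all sequences that begin with some finite word $u$. Shift $t$ so that $m=0$.

Let $G_u$ be the composition corresponding to $u$. For $n\ge|u|$, put $\Phi_n=G_u\circ G_0^{n-|u|}$ and
$$\alpha(t)=\Phi_n(\gamma(t+n)),\qquad\alpha_n(t)=\Phi_n(\gamma(t+n)+2\pi i).$$
These are the curves $\gamma_s$ for $s=u00\ldots$ and for the same sequence with $s_n$ changed to $1$. They are disjoint, and $\alpha_n\to\alpha$ uniformly. Let $\phi,\phi_n$ be their parametrizations from the definition of $\Sigma_{m,M}$. Put
$$I_1=\phi^{-1}\alpha([\tfrac12,\tfrac32]),\qquad I_2=\phi^{-1}\alpha([\tfrac32,\tfrac52]).$$

Every subsequential limit of $\phi^{-1}\circ\phi_n$ is univalent near $[0,1]$ and maps $[0,1]$ onto itself. Extend the real part of $\phi^{-1}\circ\phi_n$ holomorphically from $[0,1]$ and invert it. This shows that, for large $n$, the arc $\phi^{-1}\alpha_n([0,3])$ is the graph of a real function $h_n$. By compactness, the $h_n$ are holomorphic and uniformly bounded on a fixed neighbourhood of $I_1\cup I_2$. Put $L_n=-\log\|h_n\|_{I_1}$, which is finite and tends to $\infty$.

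**Step 3: $L_n$ grows at most exponentially.** For $t\in[\frac12,\frac52]$ let $d_n(t)=\operatorname{dist}(\alpha(t),\alpha_n([0,3]))$. Then $d_n(t)\asymp|h_n(\phi^{-1}\alpha(t))|$. This distance is attained at parameters that tend uniformly to $t$.

The conformal map $G_u\circ G_0\circ G_u^{-1}$ sends $\alpha(t+1)$ to $\alpha(t)$, and $\alpha_n(t+1)$ to $\alpha_{n+1}(t)$. Hence $\|h_n\|_{I_2}\asymp\|h_{n+1}\|_{I_1}$. By the two-constants theorem, $\|h_n\|_{I_1}\le C\|h_n\|_{I_2}^\tau$ for a fixed $\tau>0$. Therefore $\tau L_{n+1}\le L_n+C$, and so
$$L_n\le C^n.\tag{16}$$

**Step 4: $L_n$ grows faster than any exponential.** By Bernstein's approximation theorem, a polynomial of degree $O(L_n)$ approximates $h_n$ on $I_1$ to within $e^{-L_n}/10$. Markov's inequality then gives a subinterval of $I_1$, of length at least $cL_n^{-2}$, on which $|h_n|\ge e^{-L_n}/2$. Let $a,b$ be the endpoints of the corresponding subarc of $\alpha$.

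By (4) and Koebe's distortion theorem,
$$d_n(t)\le|\alpha_n(t)-\alpha(t)|\le C/|(F^n)'(\alpha(t))|.$$
So $|(F^n)'|\le Ce^{L_n}$ on this subarc, and $|F^n(a)-F^n(b)|\le Ce^{L_n}$. The third bound in (3) gives $|F^{n-1}(a)-F^{n-1}(b)|\le CL_n$.

Put $\mu_j=\min_{[0,3]}\operatorname{Re}F^j\circ\alpha$. For $j\ge|u|$ we have $F^j(\alpha(t))=\gamma(t+j)$, so $\mu_j\to\infty$. Repeated use of the first bound in (3) gives
$$cL_n^{-2}\le|a-b|\le CL_n\prod_{j=1}^{n-1}\frac{4\pi}{\mu_j}.$$
Hence $L_n^{1/n}\to\infty$, which contradicts (16). ∎
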